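\documentclass[a4paper]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\I}{\mathcal I}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\D}{\mathsf D}
\newcommand{\m}{\mathsf m}
\newcommand{\T}{\mathrm T}
\newcommand{\1}{\mathbf 1}
\newcommand{\PPo}{\mathbf P^{\omega,\eps}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\numberwithin{equation}{section}

\begin{document}
\title[Tracy--Widom fluctuations for RWRE]{Tracy--Widom fluctuations for random walks in weak random environments of fixed strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

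\begin{abstract}
A random walk moves in a space-time i.i.d.\ environment with an arbitrary bounded distribution. We prove that if the disorder is small but fixed, the logarithm of the transition probability in the large deviation regime fluctuates on the scale $N^{1/3}$ and converges to the parabolic Airy$_2$ process. The result holds uniformly down to the critical disorder at which Corwin and Gu obtained the stochastic heat equation. We also obtain Tracy--Widom fluctuations for directed polymers with bounded weights at a fixed high temperature. The proof shows that the directed landscape is locally attracting under renormalization.
\end{abstract}
\maketitle

\section{Introduction}
Let $\omega=\{\omega_{i,j}:i,j\in\Z\}$ be i.i.d.\ random variables under $\P$, with
\begin{equation}\label{eq:law}
\E\,\omega_{i,j}=0,\qquad \E\,\omega_{i,j}^2=1,\qquad |\omega_{i,j}|\le B .
\end{equation}
Given $\omega$ and a small $\eps>0$, the random walk in random environment (RWRE) starts at $S_0=0$ and moves according to
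\[
\PPo(S_{n+1}=j\pm1\mid S_n=j)=\tfrac12(1\pm\eps^{1/2}\omega_{n,j}).
\]
The probability that it travels with a velocity $v\in(0,1)$ for $N$ steps decays exponentially in $N$ \cite{RASY}. At $\eps=0$ the rate is $\I(v)=\frac{1-v}2\log(1-v)+\frac{1+v}2\log(1+v)$. Kardar--Parisi--Zhang (KPZ) universality predicts that for every $\eps>0$ the random correction to the exponent is of order $N^{1/3}$ and has the GUE Tracy--Widom law.

Barraquand and Corwin \cite{BC} confirmed this for tail probabilities in the exactly solvable Beta environment. Oviedo, Panizo and Ram\'irez \cite{OPR} enlarged the range of parameters. They also treated environments of vanishing strength that match many Beta moments, at velocities tending to $1$. For general environments, Tracy--Widom fluctuations are known in directions that approach an axis \cite{GRSZ}.

At a fixed velocity and for a general environment, Corwin and Gu \cite{CG} proved that when $N\eps^2$ converges, the rescaled transition probability converges to the solution of the stochastic heat equation (SHE)
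\begin{equation}\label{eq:she}
\partial_t\ZZ=\tfrac12\partial_{xx}\ZZ+\ZZ\dot W ,
\end{equation}
up to a change of units. Das, Drillick and Parekh \cite{DDP} and Parekh \cite{Pa} found the same equation for fixed environments at moderate deviations. Both papers describe the Tracy--Widom regime for general environments as open.

The situation for directed polymers is similar. The SHE appears at inverse temperature $N^{-1/4}$ \cite{AKQ}. Tracy--Widom limits are known at inverse temperature $N^{-a}$, for a range of $a\in(0,1/4)$ that depends on how many moments agree with those of the log-gamma polymer \cite{KQ,Ra}.

\subsection{Main result}
We show that the disorder need not vanish and that no moments need to be matched. Write $[y]_N$ for the largest integer at most $y$ with the parity of $N$. Let $\mathcal A$ be the Airy$_2$ process, so that $\mathcal A(0)$ has the GUE Tracy--Widom law.

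\begin{thm}\label{t:main}
Fix $B\ge1$ and $v\in(0,1)$. There is $\eps_0>0$ such that for every law satisfying \eqref{eq:law} and every $\eps\in(0,\eps_0]$ there are constants $\I_\eps,\mathcal J_\eps\in\R$ and $\sigma_\eps,\ell_\eps>0$ for which
\begin{equation}\label{eq:main}
\frac{\log\big(\eps^{-1}\PPo(S_N=[vN+\ell_\eps N^{2/3}x]_N)\big)+\I_\eps N+\mathcal J_\eps\ell_\eps N^{2/3}x}{\sigma_\eps N^{1/3}}\Rightarrow\mathcal A(x)-x^2
\end{equation}
in finite-dimensional distributions. This holds as $N\to\infty$ with $\eps$ fixed, and more generally along every sequence with $\eps\le\eps_0$ and $N\eps^2\to\infty$. As $\eps\to0$,
\begin{equation}\label{eq:const}
\I_\eps-\I(v)\sim\frac{v^4\eps^2}{6(1-v^2)},\qquad\sigma_\eps^3\sim\frac{2v^4\eps^2}{1-v^2}.
\end{equation}
\end{thm}

The same proof applies to the directed polymer. Let $\mathbf E^0$ denote expectation for the simple symmetric walk.

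\begin{thm}\label{t:poly}
Fix $B\ge1$ and $v\in(-1,1)$. There is $\beta_0>0$ such that for every law satisfying \eqref{eq:law} and every $\beta\in(0,\beta_0]$ there are $F_\beta\in\R$ and $\sigma_\beta>0$ for which
\[
\frac{\log\mathbf E^0\big[e^{\beta\sum_{n<N}\omega_{n,S_n}}\1\{S_N=[vN]_N\}\big]-F_\beta N}{\sigma_\beta N^{1/3}}\Rightarrow\mathcal A(0)\qquad\text{as }N\to\infty.
\]
\end{thm}

\begin{rem}
The condition $N\eps^2\to\infty$ cannot be weakened, by \cite{CG}. We do not prove the full universality conjecture, which allows disorder of any strength. Our $\eps_0$ depends on $v$ and $B$, and it comes from a compactness argument, so it is not explicit.
\end{rem}

Here is an outline of the proof. For small $\eps$ the model is close to the SHE for a long time. At one large scale it is therefore close to the directed landscape, by a theorem of Wu \cite{Wu}. We show that from this scale on, its distance to a four-parameter family of landscapes decays geometrically. If the decay failed, we would divide the error by its size at the first bad scale and pass to a limit. The limit solves a linearized renormalization equation on all smaller scales. By reversing time in the stationary evolution, we prove that such solutions form a space of dimension at most four. The four parameters already account for all of them, so the error could have been removed by adjusting the parameters.

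The scheme is modelled on the compactness method of regularity theory \cite{AL}, and on the physicists' count of relevant and marginal perturbations of a fixed point. Comparison with the KPZ fixed point by interpolation in time appears in \cite{QS,DZ}. Appendix~\ref{app} is a quantitative version of the chaos expansion argument of \cite{AKQ,CG}.

\section{Proof of Theorems \ref{t:main} and \ref{t:poly}: stability of the directed landscape}
We first define a distance between random kernels. We then state three results and deduce the theorems from them. Throughout,
\[
\vp(x)=|x|^{3/2},\qquad\kappa=0.01,\qquad\alpha=0.495,\qquad K=2^{3000}.
\]
Constants $c,C>0$ may change between lines. Outside the appendix, products are max-plus products. Thus $hM(y)=\sup_x\{h(x)+M(x,y)\}$, and $Mg$, $hMg$, $MM'$ are defined in the same way.

\subsection{Fields}
A \emph{field with defect $\eta$} is a family of random kernels $M_{s,t}(x,y)\in[-\infty,\infty)$, $s\le t$, $x,y\in\R$, with the following properties.
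\begin{enumerate}
\item[(F1)] Kernels on disjoint time intervals are independent. The law is invariant under a group of spatial translations of mesh at most $\eta$. It is also invariant under each time shift, combined with a spatial translation of size at most $\eta$.
\item[(F2)] $M_{s,u}M_{u,t}\le M_{s,t}$. If $t-s\le3$, then also $M_{s,t}\le M_{s,u}M_{u,t}+\eta$.
\item[(F3)] For open intervals $I$ there are kernels $M^I_{s,t}\le M_{s,t}$, independent for disjoint intervals, such that for $x,y\in I$ and $t-s\le3$,
\[
M_{s,t}(x,y)\le\eta+\max\Big\{M^I_{s,t}(x,y),\ \sup_{s\le u\le t,\,z\in\partial I}\big(M_{s,u}(x,z)+M_{u,t}(z,y)\big)\Big\}.
\]
\end{enumerate}
In a \emph{lattice field}, time runs over $r^{-1}\Z$ for an integer $r$ and the kernels are constant on spatial cells. For $n\in\Z$ put
\[
M^{(n)}_{s,t}(x,y)=K^{-n/3}M_{K^ns,K^nt}(K^{2n/3}x,K^{2n/3}y).
\]
We say that $M$ satisfies $\T(\Gamma,C_0)$ if for all $u\ge0$,
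\begin{align}
\P\big(M_{s,s+3}(x,y)>u-\Gamma\vp(x-y)\big)&\le C_0e^{-u^\kappa},\label{eq:Tup}\\
\P\big(M_{s,t}(x,y)<-u\big)&\le C_0e^{-u^\kappa}\qquad\text{if }|x-y|\le t-s\le3.\label{eq:Tlow}
\end{align}

We use these facts about the directed landscape $\LL$. All Brownian motions have variance $2$.
\begin{enumerate}
\item[(L1)] \cite{DOV} $\LL$ satisfies (F1) and (F2) with $\eta=0$. Its law is invariant under $1{:}2{:}3$ scaling and under reflections of space and time. The process $\LL_{0,1}(0,y)$ has the law of $\mathcal A(y)-y^2$. For $x<x'$, the difference $\LL_{s,t}(x',y)-\LL_{s,t}(x,y)$ is nondecreasing in $y$. The process $\mathcal R_{s,t}(x,y)=\LL_{s,t}(x,y)+(x-y)^2/(t-s)$ is stationary in $(x,y)$, and its increments over distance $d$ are sub-Gaussian on the scale $\sqrt d$. The supremum of $|\mathcal R|$ over $x,y$ in unit intervals and $0\le s<t\le1$ has tail $Ce^{-cu^{3/2}}$.
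\item[(L2)] \cite[Corollary 1.3]{Da} The increments of $\mathcal A(y)-y^2$ on $[0,1]$ have a bounded density with respect to Wiener measure.
\item[(L3)] The $\LL$-lengths of paths contained in disjoint open spatial strips are independent. In particular (F3) holds with $\eta=0$.
\item[(L4)] Let $h$ be a two-sided Brownian motion and put $h\ominus\LL=-((-h)\LL)$. Then $(h,h\LL_{0,t})$ and $(h\ominus\LL_{0,t},h)$ have the same law modulo a common additive constant.
\end{enumerate}
For (L3), take independent exponential last passage environments, one for each strip, and a further environment that agrees with each of them on its strip, as in \cite{HP}. Passage times and geodesics converge jointly \cite{DV}. So the limits agree at nearby points of a strip, and these values determine path lengths. For (L4), the time reversal of stationary TASEP at density $1/2$ is TASEP with the sign of the height changed. This passes to the limit by \cite{MQR,NQR}.

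For small $\theta=(a,b,\sigma,\mu)\in\R^4$ put $\bar\theta=(0,0,\sigma,\mu)$ and
\begin{align*}
\LL^\theta_{s,t}(x,y)&=e^\sigma\LL_{s,t}(e^\mu x,e^\mu y)+a(t-s)+b(y-x),\\
M^{[\theta]}_{s,t}(x,y)&=M_{s,t}(x,y)-a(t-s)-b(y-x).
\end{align*}

\subsection{The distance}
\emph{Data} are pairs $(h,g)$, where $h:\R\to[-\infty,\infty)$ is arbitrary, $g$ is continuous, and $\m=\sup(h+g)$ is finite. Define
\begin{align*}
q(x,y)&=h(x)+g(y)-4\vp(x-y),&\m^+&=\sup q,\\
\bar q(z)&=\sup_{x,y}\{h(x)+g(y)-\vp(x-z)-\vp(y-z)\},&d(z)&=(\m-\bar q(z))_+,\\
\rho(z)&=1+\sup_{y\ne y'}\frac{|g(y)-g(y')|}{|y-y'|^\alpha(1+|y-z|+|y'-z|)^{1-\alpha}},&w&=\int\Big(\frac{\rho(z)}{1+d(z)}\Big)^{100}dz.
\end{align*}
We call $d$ the \emph{depth} and $w$ the \emph{weight}. The weight counts the places where $h+g$ is nearly maximal, and penalizes the roughness of $g$ there. We only use data with $w<\infty$.

Data may also live on finitely many disjoint copies of $\R$, called lines. Then $\m$ and $\m^+$ are maxima over the lines, and $w$ is a sum over them. Each line carries an independent copy of $M$, and $hMg$ is the maximum over the lines. Set
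\[
\|M-M'\|=\sup_{f,h,g}w^{-1/4}\,\big|\E f(hM_{0,1}g)-\E f(hM'_{0,1}g)\big|,
\]
where $f$, here and below, ranges over $1$-Lipschitz functions. We use the same norm for any function of $(f,h,g)$.

Let $\KK_R$ be the set of data on one line such that $h=-\infty$ and $g$ is locally constant outside $[-R,R]$, and $|\sup h|,|g(0)|,\rho(0)\le R$. We compare data by the uniform distance for $g$ and the Hausdorff distance between the hypographs of $e^h$. Then $\KK_R$ is totally bounded.

\subsection{Three results}
Let $\mathbf E^v$ refer to the simple walk with drift $v$, and put
\[
Z(i,x;j,y)=\mathbf E^v\Big[\prod_{n=i}^{j-1}\big(1+\eps^{1/2}\omega_{n,S_n}(S_{n+1}-S_n)\big)\1\{S_j=y\}\,\Big|\,S_i=x\Big].
\]
Then $\PPo(S_N=y)=e^{-N\I(v)-(y-vN)\I'(v)}Z(0,0;N,y)$. Let
\[
r_*=\frac{1-v^2}{4v^4\eps^2},\quad r=\lceil r_*\log^4(1/\eps)\rceil,\quad T=\frac r{r_*},\quad\ell_0=2^{1/3}T^{2/3}\sqrt{(1-v^2)r_*},
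\]
and
\begin{equation}\label{eq:field}
M_{s,t}(x,y)=(T/2)^{-1/3}\Big\{\log Z\big(rs,[vrs+\ell_0x]_{rs};rt,[vrt+\ell_0y]_{rt}\big)+\frac{T(t-s)}{24}\Big\}.
\end{equation}
Below, $C_0$ is always taken larger than a suitable absolute constant.

\begin{lem}\label{l:entry}
There is $C_0=C_0(v,B)$ such that along any sequence $\eps\to0$ and any sequence of laws satisfying \eqref{eq:law}, the lattice fields \eqref{eq:field} have these properties.
\begin{enumerate}
\item[(a)] $M^{(n)}$ has defect $o(1)K^{-n/4}$, uniformly in $n\ge0$.
\item[(b)] For each fixed $n\ge0$, $M^{(n)}$ eventually satisfies $\T(300,C_0)$.
\item[(c)] For each fixed $n\ge0$ and $R$, the Prokhorov distance between the laws of $hM^{(n)}_{0,1}g$ and $h\LL_{0,1}g$ tends to $0$ uniformly on $\KK_R$.
\end{enumerate}
\end{lem}

The main step does not refer to the RWRE.

\begin{prop}\label{p:stab}
There is an absolute $c_*>0$ with the following property. Let a sequence of lattice fields satisfy \textup{(a)--(c)}, and let $\delta>0$. For all but finitely many of these fields there is $\theta$ with $|\theta|\le\delta$ such that, for every $n\ge0$, the field $(M^{[\theta]})^{(n)}$ satisfies $\T(200,2C_0)$ and
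\[
\|(M^{[\theta]})^{(n)}-\LL^{\bar\theta}\|\le\delta K^{-c_*n}.
\]
\end{prop}

\begin{lem}\label{l:point}
Consider a sequence of fields $M$ and of small parameters $\bar\theta\to\bar\theta_\infty$. Suppose that the defect of $M^{(-j)}$ tends to $0$ for each $j\ge-1$. Suppose also that for each $j\ge1$, $M^{(-j)}$ eventually satisfies $\T(200,2C_0)$ and $\|M^{(-j)}-\LL^{\bar\theta}\|\to0$. Then
\[
(M_{0,t}(x,y_l))_{l\le k}\Rightarrow(\LL^{\bar\theta_\infty}_{0,t}(x,y_l))_{l\le k},
\]
locally uniformly in $t\in(0,3]$, $x$ and $y_1,\dots,y_k$. Moreover, $M$ eventually satisfies $\T(300,C_0)$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Lemma~\ref{l:entry}, for each $\delta$ the conclusion of Proposition~\ref{p:stab} holds for all sufficiently small $\eps$, uniformly in the law. Fix a small $\delta$ and let $\eps_0$ be the corresponding threshold. Put
\[
\I_\eps=\I(v)+\frac1{24r_*}-\Big(\frac T2\Big)^{1/3}\frac ar,\quad\mathcal J_\eps=\I'(v)-\Big(\frac T2\Big)^{1/3}\frac b{\ell_0},\quad\sigma_\eps=\frac{e^\sigma}{(2r_*)^{1/3}},\quad\ell_\eps=\frac{e^{-\mu}\ell_0}{r^{2/3}}.
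\]
If $N/r\to\infty$, choose $n$ with $t=N/(rK^n)\in(1/K,1]$. Lemma~\ref{l:point}, applied along subsequences to $(M^{[\theta]})^{(n)}$, gives \eqref{eq:main}. The factor $\eps^{-1}$ is negligible here because $\log(1/\eps)=O(T^{1/4})$. This covers fixed $\eps$. It also shows that $\theta$ is unique, so $\theta\to0$ as $\eps\to0$, which gives \eqref{eq:const}.

It remains to treat sequences with $N/r$ bounded and $N\eps^2\to\infty$. Then $\eps\to0$, and replacing $\theta$ by $0$ changes the centering by $o((N\eps^2)^{1/3})$. Now \eqref{eq:main} follows from the comparison \eqref{eq:many} with the SHE and from Wu's theorem \eqref{eq:wu}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:poly}]
Write $e^{\beta\omega}/\E e^{\beta\omega}=1+\eps^{1/2}\omega'$, where $\omega'$ has variance one. For small $\beta$ we have $\eps\sim\beta^2$ and $|\omega'|\le2B$. Delete the factor $S_{n+1}-S_n$ from $Z$ and the factor $v^4$ from $r_*$. Lemma~\ref{l:entry} holds with the same proof, the slopes in \eqref{eq:chaos} being replaced by $1$. We conclude as before.
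\end{proof}

\section{Weights and locality}
In this section $M$ satisfies $\T(200,2C_0)$ and has a small defect $\eta$. We write $\LL$ for any $\LL^{\bar\theta}$ with $\theta$ small, which only affects constants. We often use the inequality $\vp(x_1+\dots+x_k)\le\sqrt k\sum\vp(x_i)$.

\subsection{A priori bounds}
Let
\[
\xi_z=1+\sup\{M_{s,t}(x,y)+100\vp(x-y)-\vp(x-z):0\le s\le t\le1,\ x,y\in\R\}.
\]
We claim that
\begin{equation}\label{eq:xi}
\P(\xi_z>u)\le Ce^{-u^\kappa/2}.
\end{equation}
For a landscape this follows from (L1). For a lattice field, consider the event that $M_{s,t}(x,y)>u$ for some $0\le s\le t\le1$, $x\in[i,i+1]$ and $y\in[j,j+1]$. Take the largest such $s$ and extend back to position $i$ at time $-1$. By independence and \eqref{eq:Tlow}, this loses at most $C$ with conditional probability at least $1/2$. Then take the first $t\ge0$ with $\sup_{y\in[j,j+1]}M_{-1,t}(i,y)>u-C$ and extend to position $j$ at time $2$. So the event has probability at most $4\P(M_{-1,2}(i,j)>u-2C)$. Summing over $i,j$ with \eqref{eq:Tup} gives \eqref{eq:xi}. From now on $\xi_z$ denotes the sum of these variables over the fields in use.

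A \emph{chain} is a sequence $x_0,\dots,x_k$ with $k\le6$. Consecutive points are linked either by a kernel of $M$ or $\LL$ with times in $[0,1]$, or by $-100\vp(x_{i+1}-x_i)$. Its value is $h(x_0)+g(x_k)$ plus the sum of the links. Put $\Sigma=\sum\vp(x_{i+1}-x_i)$. If $z$ is within distance $1$ of the convex hull of the chain, then $\vp(x_i-z)$ and $\vp(x_i-\lfloor z\rfloor)$ are at most $3\Sigma+C$. Hence
\begin{equation}\label{eq:chain}
\text{value}\le\min\{\bar q(z),q(x_0,x_k)\}+C\xi_{\lfloor z\rfloor}-\Sigma.
\end{equation}

Fix $x_*$ with $(h+g)(x_*)\ge\m-1$. Let $\xi^-$ be one plus the negative parts, at $(x_*,x_*)$, of the boundedly many kernels in use. Let $d_n=\sup_{[n,n+1)}d$, and put $\Xi=\xi^-+\sup_n(C\xi_n-d_n/10)_+$, with $C$ from \eqref{eq:chain}. Since $\sum_n(1+d_n)^{-100}\le w$,
\begin{equation}\label{eq:Xi}
\P(\Xi>u)\le C_mwu^{-m}\qquad\text{for all }m.
\end{equation}
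For $|z-x|\le1$ we have $\bar q(z)\ge q(x,y)-3$ and $q(x,y)\le\m+C\rho(z)^3$. Therefore $w\ge c$ and $\m^+-\m\le Cw^{1/8}$. By \eqref{eq:chain},
\begin{equation}\label{eq:apriori}
\|hM_{0,1}g-\m\|_{L^2}\le Cw^{1/8}.
\end{equation}
The same bound holds for $\vp(x-y)$ at nearly optimal pairs $(x,y)$. Consequently, for small $\theta$,
\begin{equation}\label{eq:gauge}
\|M^{[\theta]}-M\|\le C(|a|+|b|).
\end{equation}

\subsection{Replacing one slab at a time}
Put
\[
\Delta_j(f,h,g)=\E f(hM^{(-j)}_{0,1}g)-\E f(h\LL_{0,1}g).
\]
Let $L=K^j$ with $j\ge1$, and $t=n/L\le1$. For $1\le i\le n$ define $h_i=hM_{0,(i-1)/L}$, with $h_1=h$, and $g_i=\LL_{i/L,t}\,g$. A hat denotes magnification to the units of one slab: $\hat h(x)=L^{1/3}h(L^{-2/3}x)$ and $\hat f(u)=L^{1/3}f(L^{-1/3}u)$. Replacing the slabs from the last to the first gives
\begin{equation}\label{eq:tel}
\E f(hM_{0,t}g)-\E f(h\LL_{0,t}g)=L^{-1/3}\sum_{i=1}^n\E\,\Delta_j(\hat f,\hat h_i,\hat g_i)+O(L\eta).
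\end{equation}
The data in each term should be translated by the small amount allowed in (F1). This does not change weights, and we suppress it.

\begin{lem}\label{l:weight}
The weight $w_i$ of $(\hat h_i,\hat g_i)$ satisfies $\|w_i\|_{L^2}\le CLw$. This remains true if $\LL$ replaces $M$ on an initial time interval. If $L$ is large and $i<n$, then $\E w_i\le L^{-20}w+C_L$.
\end{lem}

\begin{proof}
Fix $z$ and write $\rho,d$ for $\rho(z),d(z)$. Let $\hat\rho,\hat d$ be the corresponding quantities for $(\hat h_i,\hat g_i)$ at $L^{2/3}z$.

\emph{Roughness.} Let $s=t-i/L$ and $\mathcal R=\mathcal R_{i/L,t}$. Let $\chi\ge1$ be the least constant such that
\[
|\mathcal R(x,y)-\mathcal R(x',y')|\le\chi(|x-x'|+|y-y'|)^\alpha V^{1/4}
\]
whenever the four points are within distance $V\ge1$ of $z$. By (L1) and Kolmogorov's criterion, its moments are bounded uniformly in $s$.

Given $x,x'$, put $V=1+|x-z|+|x'-z|$, and let $y$ be optimal for $g_i(x)$. If $|y-x|\le V$, use the competitor $y+x'-x$ for $g_i(x')$. If $|y-x|>V$, comparison with the competitor $x$ for $g_i(x)$ gives $|y-x|/s\le C(\rho+\chi)$, and we use the competitor $y$ for $g_i(x')$. In both cases
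\[
g_i(x)-g_i(x')\le C(\rho+\chi^2)|x-x'|^\alpha V^{1-\alpha}.
\]
If $s\ge1/L$ and $V\le2$, then $|y-x|/s\le C(\rho+\chi+L)$, and the competitor $y$ gives
\[
g_i(x)-g_i(x')\le C\rho|x-x'|+C_L(\rho^{1/2}+\chi^2)|x-x'|^\alpha.
\]
Magnification multiplies the ratio defining $\rho$ by at most $L^{(1-2\alpha)/3}$, and by at most $CL^{-1/3}$ when $V\ge2$. Hence
\[
\hat\rho\le CL^{1/300}(\rho+\chi^2),\qquad\text{and}\qquad\hat\rho\le CL^{-1/3}\rho+C_L(\rho^{1/2}+\chi^2)\quad\text{if }i<n.
\]

\emph{Depth.} Let $\m_i=\sup(h_i+g_i)\ge\m-\xi^-$. By \eqref{eq:chain}, $\hat d\ge L^{1/3}(\m_i-\bar q(z)-C\xi_{\lfloor z\rfloor})_+$. Thus the $L^4$ norm of $(1+\hat d)^{-100}$ is at most $C(1+d)^{-100}$. This bound improves by a factor $L^{-100/3}$ when $d$ is large depending on $L$. Integrating in $z$, with the Jacobian $L^{2/3}$, proves the first assertion.

\emph{Contraction.} Let $i<n$, and take $U$ large depending on $L$. By these bounds, the points with $\rho>U$ or $d>U$ contribute at most $CL^{-32}w$ to $\E w_i$. Let $\mathcal O$ be the set of remaining points. It contributes at most $C_L|\mathcal O|$, so it suffices to show that it contributes $o(|\mathcal O|)$ as $|\mathcal O|\to\infty$.

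Each point of $\mathcal O$ is within distance $C_U$ of a point $x$ with $(h+g)(x)\ge\m-C_U$. So there are many widely separated points $x$ of this kind. By \eqref{eq:Tlow} and Markov's inequality, with high probability half of them have $h_i(x)\ge h(x)-C$. By (L3) and the unbounded support of the Tracy--Widom law, the maximum of $\LL_{i/L,t}(x,x)$ over that half tends to infinity in probability. So does $\m_i-\m$. Since $\bar q\le\m+CU^3$ on $\mathcal O$, we get $\hat d\to\infty$ in probability, uniformly on $\mathcal O$.
\end{proof}

Inserting the lemma in \eqref{eq:tel} gives
\begin{align}
\|\Delta_0\|&\le C_L(\|\Delta_j\|+\eta),\label{eq:step}\\
|\Delta_0(f,h,g)|&\le\|\Delta_j\|\,(CL^{-1/12}w^{1/4}+C_L)+L\eta\qquad\text{for large }L.\label{eq:LY}
\end{align}

\begin{proof}[Proof of Lemma \ref{l:point}]
In the units of $M^{(-1)}$, the interval $[0,3]$ consists of $3K$ slabs. In slab $i$ the kernels are at most $Y_i+2K^{-3}\vp(x)-100\vp(x-y)$, where $Y_i=C+\sup_{z\in\Z}(\xi_z-K^{-3}\vp(z))$. The $Y_i$ are independent, with tails $Ce^{-u^\kappa/4}$. Summing and returning to the original units,
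\[
M_{0,3}(0,y)\le K^{-1/3}\textstyle\sum_iY_i+1-600\vp(y).
\]
We have $(\sum Y_i)^\kappa\le\sum Y_i^\kappa$ and $K^{\kappa/3}=2^{10}$. So the probability in \eqref{eq:Tup}, with $\Gamma=300$, is at most $Ce^{-2(u+\vp(x-y))^\kappa}$. Following a straight line shows in the same way that the probability in \eqref{eq:Tlow} is at most $Ce^{-2u^\kappa}$. Hence $M$, and then $M^{(1)}$, satisfy $\T(300,C)$ for some $C$.

Let $\tau=K^{-j}$, and let $t'$ be the multiple of $\tau$ with $\tau\le t-t'<2\tau$. Put
\[
X_U(y)=\sup_{y'}\{M_{0,t'}(x,y')-U|y-y'|\}.
\]
The variable $\max_l(X_U(y_l)-u_l)$ has the form $hM_{0,t'}g$. So by \eqref{eq:tel}, applied to $M^{(1)}$, the $X_U(y_l)$ converge jointly to their landscape analogues.

Apply \eqref{eq:xi} and \eqref{eq:Tlow} to $M^{(-j)}$ on $[t',t]$. They show that, up to errors of order $\tau^{1/3}$ in probability, $M_{0,t}(x,y)$ lies between $X_{1/\tau}(y)$ and $X_{\tau^{-1/3}}(y)$. For the lower bound, note that the optimizer is independent of $M_{t',t}$ and at distance of order $\tau$ from $y$. Letting $\tau\to0$ proves the convergence.

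Finally we check $\T(300,C_0)$. For large $u+|x-y|$ it follows from the first paragraph. For $t-s\le3/K$, \eqref{eq:Tlow} follows from the hypothesis on $M^{(-1)}$. The remaining parameters form a compact set modulo translations, and there we use the convergence and (L1).
\end{proof}

\subsection{Locality}
Fix $c_*\le1/200$; its value is chosen in Section~\ref{s:liou}. A sequence of triples $(M,\LL^{\bar\theta},\lambda)$ with $\theta\to0$ and $\lambda\to0$ is \emph{tame} if, for $0\le j\le10\log_K(1/\lambda)$, the field $M^{(-j)}$ satisfies $\T(200,2C_0)$, has defect at most $\lambda^{20}$, and
\begin{equation}\label{eq:tame}
\|\Delta_j\|\le CK^{c_*j}\lambda.
\end{equation}
The proofs below use only $j\le9\log_K(1/\lambda)$. So they also apply to $M^{(-j)}$ for each fixed $j$.

Two triples $(f,h,g)$ and $(f',h',g')$ with the same $\m$ are \emph{$A$-equivalent} if there are finitely many disjoint open intervals in the lines of the first, and disjoint copies of them with the same coordinates in the lines of the second, such that:
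\begin{enumerate}
\item[(i)] both depths are at least $A$ outside the intervals;
\item[(ii)] $h(x)=h'(x)$ and $g(y)=g'(y)$ whenever $x,y$ lie in one interval and $\max(q,q')(x,y)>\m-A$;
\item[(iii)] $f=f'$ on $[\m-A,\m^++A]$.
\end{enumerate}
The point of the next lemma is the factor $\lambda$.

\begin{lem}\label{l:loc}
For a tame sequence, $A$-equivalent triples with $A\ge1$, and every $m$,
\[
|\Delta_0(f,h,g)-\Delta_0(f',h',g')|\le C_m\lambda A^{-m}(w+w')^2+C\lambda^2.
\]
\end{lem}

\begin{proof}
Take $\m=0$. By (F3) we can couple the fields for the two triples so that their restrictions to the matched intervals coincide. Suppose that $\Xi\le A/10$ for both. By \eqref{eq:chain}, a chain whose hull leaves the intervals has value at most $-0.8A$. A chain of value above $-0.6A$ has $q(x_0,x_k)>-A$. By (F3) and (ii), such a chain has the same value for both triples, up to $\eta$ for each $M$-link. Moreover the optimal values lie in $[-A/10,\m^++A/10]$. With \eqref{eq:Xi} and \eqref{eq:apriori}, this bounds the difference in the lemma, without using tameness, by
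\begin{equation}\label{eq:loc0}
C_mA^{-m}(w+w')^2+C\eta.
\end{equation}

Now use \eqref{eq:tel} with $L=K$, and apply the same coupling outside slab $i$. On the event above, the new data satisfy $\bar q\le-0.8A$ outside the intervals, in the original units. Suppose a pair $(x,y)$ has new $q$-value above $-A/2$ for one triple. Comparing nearly optimal chains in both directions gives $g_i(y)=g_i'(y)$ and $|h_i(x)-h_i'(x)|\le\eta$. So after changing $h_i'$ by at most $\eta$, the magnified triples are $K^{1/4}A$-equivalent, with the same intervals. Off this event we use \eqref{eq:tame}, \eqref{eq:Xi} and Lemma~\ref{l:weight}.

Thus a bound $\Phi_{j+1}(A)(w+w')^2+B_{j+1}$ for $\Delta_{j+1}$ gives such a bound for $\Delta_j$, with
\[
\Phi_j(A)=C'\Phi_{j+1}(K^{1/4}A)+C_mK^{c_*j}\lambda A^{-m},\qquad B_j=KB_{j+1}+C\lambda^{20}.
\]
Here $C'$ does not depend on $m$. Start from \eqref{eq:loc0} at $j=\lceil4\log_K(1/\lambda)\rceil$, and take $m\ge2$ so large that $C'\le K^{m/8}$. Iterating proves the lemma.
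\end{proof}

\emph{Splitting.} Let $w\le w_0$ and let $A$ be large depending on $w_0$. Suppose $d(z)<A$, as witnessed by a pair $(x,y)$. Then $d\le A+2$ within distance $1$ of $(x+y)/2$. The bound on $w$ gives $\rho\le CA$ there, and hence $|x-z|+|y-z|\le CA^2$. It also bounds the number of separated midpoints by $CA^{100}$. So $\{d<A\}$ is covered by at most $A^C$ disjoint intervals of length at most $A^C$, on which $\rho\le A^C$.

Put each interval on its own line, with $h=-\infty$ and $g$ extended by constants outside it. Projecting $y$ and $z$ onto the interval shows that (i) holds. The resulting data are $A$-equivalent to $(h,g)$ and have weight at most $A^C$. Up to translations and additive constants, each line with $h\not\equiv-\infty$ belongs to $\KK_R$, where $R=R(A)$.

Use \eqref{eq:apriori} for large $w$, and splitting with \eqref{eq:loc0} for bounded $w$. This shows that for fields with uniform tails and vanishing defect,
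\begin{equation}\label{eq:crit}
\text{convergence in law of $hM_{0,1}g$, uniformly on every $\KK_R$, implies convergence in norm.}
\end{equation}

\section{Compactness of the normalized error}
We show that $\Delta_0/\lambda$ is equicontinuous. The idea is to replace the first and last slabs by landscapes, which smooth the data.

\begin{lem}\label{l:feller}
Fix $t,R>0$, and consider $h$ supported in $[-R,R]$ with $|\sup h|\le R$. The law of $h\LL_{0,t}$ on $[-R,R]$ is a uniformly continuous function of $h$ in total variation.
\end{lem}

\begin{proof}
These laws depend continuously on $h$ in the weak topology. So it suffices to show that they are relatively compact in total variation, and to do so for $h$ with finite rational support. By scaling and translation, take $t=1$ and the interval $[1,R]$.

Sarkar and Vir\'ag \cite[Section 3]{SV} prove the following representation through last passage values in the Airy line ensemble $\mathfrak A$. For all $k\ge k_0$,
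\[
h\LL_{0,1}(y)=\max_{l\le k}\{G_l+\mathfrak A[(0,l)\to(y,1)]\},\qquad y\in[1,R].
\]
The random integer $k_0$ does not depend on $h$. The variables $h\LL_{0,1}(0)=G_1\ge G_2\ge\cdots$ are determined by $\mathfrak A|_{(-\infty,0]}$. Off an event of uniformly small probability, we may fix $k$ and truncate the $G_l$ to a fixed compact interval.

Given $\mathfrak A|_{(-\infty,0]}$, the increments of the top $k$ lines on $[0,R]$ have a density with respect to Wiener measure \cite{CH}. Approximate this random density in $L^1$ by one that takes finitely many values, each depending only on the increments after a time $\delta\in(0,1)$. Up to time $\delta$, the last passage values are then reflected Brownian motions started from $(G_l)$. Their transition density is continuous in the starting point, by Warren's formula \cite{Wa}. So the approximating conditional laws lie in a set that is compact in total variation. Its closed convex hull is compact as well.
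\end{proof}

To replace the first slab, we need the profile produced by the later slabs to be regular.

\begin{lem}\label{l:reg}
Take a tame sequence, $(h,g)\in\KK_R$ and a fixed $\tau=K^{-j}$, $j\ge1$. Put $G=M_{\tau,1-\tau}\LL_{1-\tau,1}g$. There is a random function $\tilde G$, independent of the kernels on $[0,\tau]$, such that
\[
\E\,w(h,\tilde G)\le C_R,\qquad\E|h\mathsf NG-h\mathsf N\tilde G|=o(\lambda)\quad\text{for }\mathsf N=M_{0,\tau}\text{ and }\mathsf N=\LL_{0,\tau}.
\]
Both bounds are uniform on $\KK_R$, and $C_R$ does not depend on $\tau$.
\end{lem}

\begin{proof}
Let $\delta=10^{-6}$ and $\delta_0=K^{-1/3}/4$. Call an event $\Lambda$-likely if it fails with probability at most $C_m\Lambda^{-m}$ for every $m$. We may assume that $\Lambda$ is large.

\emph{Step 1: curvature.} Let $\Lambda\le\lambda^{-10\delta}$ and $t\in[\frac12,1]$. For each choice of its parameters, each of the following is $\Lambda$-likely:
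\begin{align}
M_{0,t}(x,y)&\ge-(x-y)^2/t-\delta_0\Lambda^2&&(|x-y|\le3\Lambda),\label{eq:curv1}\\
\sup_{|x-z|\le1,\,y}\{M_{0,t}(x,y)+b(y-x)\}&\le b^2t/4+\delta_0\Lambda^2&&(|b|\le20\Lambda).\label{eq:curv2}
\end{align}
The same holds for $M^{(-l)}$, uniformly in $l\le8\log_K(1/\lambda)$. To prove this, cut $[0,t]$ into slabs of duration $s$, a power of $K$. The leftover piece is negligible by \eqref{eq:Tlow} and \eqref{eq:xi}.

For \eqref{eq:curv1}, take $U\le\Lambda s^{1/3}\le KU$ with $U$ a large constant, and follow the straight line. In slab units the displacement $d$ per slab is bounded. The slab values are independent and have bounded moments, by \eqref{eq:xi} and by \eqref{eq:Tlow} on a boundedly finer scale. By Lemma~\ref{l:point} their means are eventually at least $-d^2-C$, with $C$ absolute. By Rosenthal's inequality it is $\Lambda$-likely that the total loss relative to the parabola is at most $Cs^{-2/3}\le C\Lambda^2/U^2$.

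For \eqref{eq:curv2}, take $z=0$ and $U=\Lambda s^{1/3}\asymp\Lambda^{1/100}$. In slab units let $b'=bs^{1/3}$ and
\[
Y=\sup_{|x|\le\Lambda^5,\,y}\{M_{0,1}(x,y)+b'(y-x)\}.
\]
This is the value of data of weight at most $C\Lambda^6$. So \eqref{eq:tame} and (L1) give $\E Y\le b'^2/4+\delta_0U^2/4$. By \eqref{eq:xi} and \eqref{eq:Tlow}, $\|Y\|_{L^m}\le C_mU^3$. Apply Rosenthal's inequality to the $t/s$ slabs. Paths that leave $[-\Lambda^5,\Lambda^5]$ at a slab boundary travel a distance at least $\Lambda^3$ in the original units, and \eqref{eq:xi} rules them out.

\emph{Step 2: one scale.} Call $F$ \emph{$\Lambda$-flat on an interval $V$} if there is a $\Lambda$-Lipschitz $\phi$ with $F\le\phi$ on $\R$ and $F\ge\phi-\Lambda^2$ on $V\cap\Z$. For such $F$ put
\[
\phi^\sharp(x)=\sup_y\{\max(F,\phi-\Lambda^2)(y)-(x-y)^2/t\}.
\]
Only $|y-x|\le2\Lambda$ matters here. So $\phi^\sharp$ is $10\Lambda$-Lipschitz and $|\phi^\sharp-\phi|\le\Lambda^2$. Let $F$ be independent of $M_{0,t}$. Then \eqref{eq:curv2}, used for all integers $b$, gives $M_{0,t}F\le\phi^\sharp+2\delta_0\Lambda^2$ on any given unit interval. Also \eqref{eq:curv1} gives $M_{0,t}F\ge\phi^\sharp-2\delta_0\Lambda^2$ at any given point at distance $3\Lambda$ inside $V$. Both statements are $\Lambda$-likely. After magnification by $K$, the Lipschitz constant is again at most $\Lambda$ and the gap is at most $\Lambda^2$.

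\emph{Step 3: iteration.} Let $G_s=M_{\tau+s,1-\tau}\LL_{1-\tau,1}g$. Put $s_0=1-2\tau$ and $s_l=K^{-l}$, down to $s_*\asymp\lambda^7$. For $\Lambda\le\lambda^{-\delta}$ put $\Lambda_l=\Lambda K^{\delta l}$. It is $\Lambda$-likely that $G_{s_0}$ is $\Lambda$-flat on $[-\Lambda^{100},\Lambda^{100}]$, and that $G_s(x)\le|x|/10$ for all $s$ and $|x|\ge\Lambda$.

Apply Step 2 successively with $\Lambda_l$, taking union bounds over $|x|\le2\Lambda^{100}$ in the original units. To keep the upper bound global, take the maximum of each majorant with $|x|-\frac32\Lambda^{100}$. The windows shrink by $C\Lambda$ in total. So it is $\Lambda$-likely that every $G_{s_l}$, magnified by $K^l$, is $\Lambda_l$-flat on the image of $V_\Lambda=[-\Lambda^{99},\Lambda^{99}]$.

In the original units, consecutive majorants differ there by at most $C\Lambda_l^2s_l^{1/3}$. Hence on the grid $s_*^{2/3}\Z\cap V_\Lambda$,
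\begin{equation}\label{eq:hold}
|G_{s_*}(y)|\le C\Lambda^2,\qquad|G_{s_*}(y)-G_{s_*}(y')|\le C\Lambda^2|y-y'|^\alpha.
\end{equation}
Off the grid, $G_{s_*}$ exceeds its neighbouring grid values by at most $\lambda^2$.

If this event holds for $\Lambda=\lambda^{-\delta}$, let $\tilde G$ interpolate the grid values linearly on $V_\Lambda$ and extend it by constants. Otherwise put $\tilde G=0$. Using \eqref{eq:hold} for all smaller dyadic $\Lambda$ gives $\E w(h,\tilde G)\le C_R$.

It remains to remove the slab $[\tau,\tau+s_*]$. Off an event of probability $O(\lambda^m)$, all nearly optimal chains stay well inside $V_{\lambda^{-\delta}}$. The slab raises the value by at most $C\lambda^2$, by \eqref{eq:xi} in its own units. It lowers the value by at most $C\lambda^2$, by \eqref{eq:Tlow} applied between a near optimizer of $h\mathsf N\tilde G$ and the closest grid point. These two points are independent of the slab. On the exceptional event we use \eqref{eq:apriori}.
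\end{proof}

Let $\mathcal C_R$ be the set of data on one line with $w,|\m|,|g(0)|\le R$ and $d(z)\ge|z|^{1/2}-R$, with the topology of local convergence. A \emph{linear solution} is a family $(D_j)_{j\ge0}$ of functions of $(f,h,g)$ with the following properties.
\begin{enumerate}
\item[(D1)] $\|D_j\|\le CK^{c_*j}$. The values of $D_j$ on $A$-equivalent triples differ by at most $C_mK^{c_*j}A^{-m}(w+w')^2$.
\item[(D2)] $D_j$ is continuous on each $\mathcal C_R$, and $D_j(f,h,g)=\int\D_j(h-u,g)\,df(u)$. The density $\D_j$ is invariant under spatial translations and under $(h,g)\mapsto(h+c,g-c)$.
\item[(D3)] For data on several lines, each in some $\KK_R$, and for almost every common shift of the $h_l$,
\[
\D_j=\sum_l\D_j(h_l,g_l)\prod_{l'\ne l}\P(h_{l'}\LL_{0,1}g_{l'}\le0).
\]
\item[(D4)] Let $(h,g)\in\KK_R$, $\tau=K^{-j_0}$ and $L=K^j$ with $j\ge j_0\ge1$. With $h_i=h\LL_{0,(i-1)/L}$ and $g_i=\LL_{i/L,1}g$,
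\[
\Big|D_0(f,h,g)-L^{-1/3}\sum_{\tau L<i\le(1-\tau)L}\E D_j(\hat f,\hat h_i,\hat g_i)\Big|\le C\tau^{1/20}w^{1/4}.
\]
\end{enumerate}
Here $\LL$ is the standard landscape. Linear solutions form a vector space.

\begin{prop}\label{p:comp}
Every tame sequence has a subsequence along which $\Delta_j/\lambda\to D_j$ in norm for every $j$, where $(D_j)$ is a linear solution.
\end{prop}

\begin{proof}
Let $(h,g)\in\KK_R$ and $\tau=K^{-j}$. Replace $M$ by $\LL$ first on $[1-\tau,1]$ and then on $[0,\tau]$. By \eqref{eq:tame} and Lemmas~\ref{l:weight} and~\ref{l:reg}, this changes $\Delta_0$ by at most $C_R\lambda\tau^{1/12-c_*}+o(\lambda)$. As in \eqref{eq:tel}, what remains is a finite sum of expectations of $\Delta_j$, evaluated at the magnifications of
\[
\big(h\LL_{0,\tau}M_{\tau,(i-1)\tau},\ \LL_{i\tau,1}g\big),\qquad1<i<1/\tau.
\]
Let $(h',g')\in\KK_R$ be close to $(h,g)$. By Lemma~\ref{l:feller} we can couple $h\LL_{0,\tau}$ with $h'\LL_{0,\tau}$ so that they agree on a large window with high probability. The same holds for $\LL_{i\tau,1}g$ and $\LL_{i\tau,1}g'$, since their optimizers are tight. By \eqref{eq:chain}, for any given $A$ the resulting triples are $A$-equivalent with high probability. On that event we use Lemma~\ref{l:loc}. Off it we use \eqref{eq:tame} and Lemma~\ref{l:weight}. Hence $\Delta_0/\lambda$ is asymptotically equicontinuous on $\KK_R$, uniformly in $f$.

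Applied to $h+u$ with $u$ small, this shows that $f$ may be mollified. By Lemma~\ref{l:loc}, only the restriction of $f$ to a compact set matters. So we also have equicontinuity in $f$, for locally uniform convergence. The same holds for each $\Delta_j$. By Arzel\`a--Ascoli we may assume that each $\Delta_j/\lambda$ converges uniformly in $f$ and on every $\KK_R$.

For several lines, replace the lines one at a time. This gives $\sum_l\E\Delta_j(f(\cdot\vee X_l),h_l,g_l)$, where $X_l$ is the maximum over the other lines. Its limit gives (D3). Splitting and Lemma~\ref{l:loc} extend the convergence uniformly to $\{w\le w_0\}$, and \eqref{eq:LY} upgrades it to convergence in norm.

Property (D1) and the invariances pass to the limit. Continuity on $\mathcal C_R$ follows by truncation from (D1). The map $df/du\mapsto D_j(f,h,g)$ is weak-$*$ continuous on bounded subsets of $L^\infty$, so it has an $L^1$ density. Lebesgue differentiation gives a measurable invariant version $\D_j$.

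For (D4), pass to the limit in \eqref{eq:tel}. The profile $hM_{0,t}$ converges in law to $h\LL_{0,t}$ in the hypograph topology, because $hM_{0,t}g$ converges whenever $g$ is a finite maximum of functions $u-U|\cdot-y|$. By \eqref{eq:chain} and Lemma~\ref{l:weight}, the evolved data lie in some $\mathcal C_{R'}$ with high probability, and their weights are uniformly integrable. Finally, the first $\tau L$ terms of \eqref{eq:tel} add up to a single term at level $j_0$, and so do the last $\tau L$. Each of these is at most $C\lambda\tau^{1/12-c_*}w^{1/4}$.
\end{proof}

\section{A Liouville theorem for linear solutions}\label{s:liou}
Consider the cone in $\R^5$ given by
\begin{equation}\label{eq:cone}
b\le h_1\le-g_1,\qquad b\le h_2\le-g_2.
\end{equation}
Brownian motion started inside a Lipschitz cone survives to time $t$ with probability of order $t^{-p}$. Here $p$ is a strictly increasing function of the principal Dirichlet eigenvalue of the spherical section \cite{BS}. Without the constraint $b\le h_2$, our cone is the product of a three-particle Weyl chamber and a half-plane, so $p=\frac32+\frac12=2$. By strict domain monotonicity of the eigenvalue, \eqref{eq:cone} has $p\ge2+2\gamma$ for some $\gamma\in(0,\frac12)$. We fix $c_*=\gamma/200$.

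\begin{prop}\label{p:liou}
The functions $D_0$, as $D$ ranges over the linear solutions, form a space of dimension at most four.
\end{prop}

\begin{proof}
In Step 3 we define four linear functionals of $D_j$. Given five solutions, choose for each $j$ a linear combination, with coefficient vector of length one, for which these functionals vanish. Along a subsequence the coefficients converge. We show that the limiting combination has $D_0=0$. Below, $D$ is the combination chosen at level $j$, so its constants in (D1) and (D4) are uniform.

Put $L=K^j$, $\ell=L^{2/3}$, $W=\lceil(\log L)^{0.9}\rceil$ and $A=\lceil L^\delta\rceil$, with $\delta$ a small absolute constant. \emph{Negligible} means $O(L^{-m})$ for every $m$.

\emph{Step 1: Brownian test data.} By splitting and continuity, it suffices to test $D_0$ on smooth $f$ with compactly supported derivative and on piecewise linear $(h_*,g_*)$. We may assume that $h_*(0)=g_*(0)=0$, and that near $\pm\infty$ the slopes of $h_*$ and $g_*$ are $\mp1$ and $0$.

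Let the \emph{tube} be the event that two independent Brownian motions are within $\delta_1$ of $h_*$ and $g_*$ in the $C^\alpha$ norm on each unit interval of $[-W,W]$. By the support theorem and the Markov property, its probability is at least $e^{-C(\delta_1)W}=L^{-o(1)}$. Outside $[-W,W]$, set the first path to $-\infty$ and extend the second by constants. These truncated data lie in a fixed $\mathcal C_R$, and they converge to $(h_*,g_*)$ as $W\to\infty$ and $\delta_1\to0$.

From now on we work in slab units. Let $\Pi$ be the measure under which $h,g$ have independent Brownian increments and the \emph{level} $h(0)+g(0)$ has Lebesgue measure. Pairs are taken modulo $(h+c,g-c)$, so $\Pi$ is translation invariant. Let $(h_0,g_0)$ have law $\Pi$. Let $\Psi$ be the indicator of the magnified tube, multiplied by the derivative of $f$ at $-L^{-1/3}(h_0(0)+g_0(0))$. Let $(h,g)$ be the truncated data evolved to the two sides of slab $i$. By (D2) and (D4), it suffices to prove for fixed $\tau$ and $\delta_1$ that
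\begin{equation}\label{eq:goal}
L^{-1/3}\sum_{\tau L<i\le(1-\tau)L}\int\E\big[\Psi\,\D_j(h,g)\big]\,d\Pi=O(L^{-c}).
\end{equation}
Let $V=[-W\ell/2,W\ell/2]$. By (L1), the following holds on $\{\Psi\ne0\}$ off an event of probability $Ce^{-cW^{3/2}}$, which is negligible. The evolved data have $\bar q\le-L^{1/3}$ outside $V/2$, and on $V$ they agree with the evolution of the untruncated data. The latter has law $\Pi$, by (L4). We may also assume that $\rho\le A^{1/10}$ on $2V/3$.

\emph{Step 2: clusters.} Call a cell $[z,z+1)$, $z\in\Z$, \emph{high} if $h+g>-A$ somewhere in it. A \emph{cluster} is a maximal set of high cells with gaps at most $A$. It is \emph{short} if its diameter is at most $A^3$. If a short cluster starts at $z$, let $I_z$ be the open $A/2$-neighbourhood of its hull. Let $(h^z,g^z)$ be the data restricted to $I_z$, as in the splitting. Put $\tilde g=\LL g$, where $\LL$ is a landscape in slab $i$. We claim that
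\begin{equation}\label{eq:cluster}
\D_j(h,g)=\sum_z\D_j(h^z,g^z)\,\P\big(h+\tilde g\le0\text{ on }V\setminus I_z\bigm|h,g\big),
\end{equation}
up to an error that is negligible in $L^1$ with respect to the level.

As the level varies, only polynomially many cluster configurations matter. So we may apply (D1) to each of them separately. If $\m<-A/4$, both sides are negligible by (D1) and condition (iii). If $\m>A$, the left side is negligible for the same reason, and so is one of the two factors in each term on the right.

Suppose $-A/4\le\m\le A$. Off a negligible event all clusters are short, since Brownian motion does not stay in a band of width $3A$ for time $A^3$. Outside the $I_z$ we have $\bar q\le-A/2$. So the data are $A/4$-equivalent to their splitting along the $I_z$, and (D3) applies. The coupling in the proof of \eqref{eq:loc0} identifies the product in (D3) with the probability in \eqref{eq:cluster}, up to a negligible error. This proves the claim.

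\emph{Step 3: time reversal and the four functionals.} By (L4) and the Markov property, we may first sample $(h,\tilde g)$ from $\Pi$ and then set
\[
g=\tilde g\ominus\LL^1,\qquad g_0=g\ominus\LL^2,\qquad h_0=h\ominus\LL^3.
\]
The kernels $\LL^1,\LL^2,\LL^3$ are independent, of durations $1$, $L-i$ and $i-1$. At negligible cost, we compute $g(x)$ using only $\LL^1$-paths that stay within distance $A$ of $x$.

Put $F=h+\tilde g$ and $n_0=2A^3$. If a short cluster starts at $z$, define
\[
O_z=\D_j(h^z,g^z)\,\1\{F\le0\text{ on }[z-n_0,z+n_0]\setminus I_z\},
\]
and otherwise let $O_z=0$. Again at negligible cost, set $O_z=0$ unless $g^z$ has $\alpha$-H\"older constant at most $A$, $|g-\tilde g|\le A$ on $I_z$, and $h,\tilde g$ oscillate by at most $A^2$ on $[z-n_0,z+n_0]$. The integral in \eqref{eq:goal} becomes $\sum_{|z|\le W\ell/3}Q_z$, where
\[
Q_z=\int\E\big[\Psi\,O_z\,\1\{F\le0\text{ on }V\setminus[z-n_0,z+n_0]\}\big]\,d\Pi.
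\]
By (D1), $\int\E|O_z|\,d\Pi\le A^CL^{c_*}$.

Let $F_\pm=F(z\pm n_0)$, and let $\zeta$ be the increment of $h-\tilde g$ over $[z-n_0,z+n_0]$. The four functionals are
\begin{equation}\label{eq:mom}
\int\E[O_z]\,F_-F_+P\,d\Pi,\qquad P\in\{1,\ \zeta,\ \zeta^2,\ F_-^2+F_+^2\}.
\end{equation}
They are linear in $D_j$, and they do not depend on $z$, $i$ or the test data. We assume that they vanish.

We can also arrange that \eqref{eq:mom} vanishes for $P=F_+^2-F_-^2$. Add to $O_z$ a multiple of
\[
\big(\1\{F(z+1)\ge-1\}-\1\{F(z)\ge-1\}\big)\,\1\{F\le0\text{ on }[z-n_0,z+n_0]\}.
\]
The added terms telescope in $\sum_zQ_z$, and the boundary terms are negligible by Step 1. The process $F$ is a Brownian motion of variance $4$, independent of the increments of $h-\tilde g$. Both $F(x)$ and $F(x)^3-12xF(x)$ are martingales that vanish when $F$ hits $0$. Therefore the added term has all four functionals equal to zero, while the fifth is $-24\int_{-1}^0u^2\,du\ne0$. The required multiple is at most $A^CL^{c_*}$.

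\emph{Step 4: the effect of $O_z$ at distance $r$.} Let $r\ge8n_0$. Consider the signed measure
\[
\E[O_z]\,\1\{F(x)\le0\text{ for }n_0\le|x-z|\le r/2\}\,d\Pi.
\]
Let $\nu_r$ be its marginal on the two values $F(z\pm r/2)$ and the increment of $h-\tilde g$ between these points. Its density is obtained by integrating $k(F_-,\cdot)\,k(F_+,\cdot)\,p(\cdot-\zeta)$ against $\E[O_z]\,d\Pi$. Here $k$ is a heat kernel killed at $0$ and $p$ is a Gaussian density, both with variance of order $r$.

This product is odd in $F_-$ and in $F_+$. So its Taylor polynomial of degree four in $(F_-,F_+,\zeta)$ involves only the five polynomials $F_-F_+P$ above, whose integrals vanish. The fifth derivatives have $L^1$ norm $O(r^{-5/2})$. Hence
\begin{equation}\label{eq:nu}
\|\nu_r\|_{TV}\le A^CL^{c_*}r^{-5/2}.
\end{equation}

\emph{Step 5: the sensitivity of $\Psi$.} Let $\Psi_r$ be $\Psi$ computed with the infima in $h\ominus\LL^3$ and $g\ominus\LL^2$ restricted to $|x-z|\ge r$. By (L3), it depends only on $(h,\tilde g)$ outside $(z-r/2,z+r/2)$ and on randomness independent of $O_z$. With $r_0=8n_0$, and $r$ running dyadically from $r_0$ to $r_1\asymp\ell/A$, write
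\[
\Psi=(\Psi-\Psi_{r_0})+\sum_{r_0\le r<r_1}(\Psi_r-\Psi_{2r})+\Psi_{r_1}.
\]
Suppose $\Psi_r\ne\Psi_{2r}$. Then for some $|y|\le W\ell$, one of the two restricted infima is attained at a point $x^*$ with $|x^*-z|\le2r$. Say it is the infimum defining $h_0(y)$. By the monotonicity in (L1), for $x\ge z+2r$,
\[
h(x)-h(x^*)\ge\LL^3(x,y)-\LL^3(x^*,y)\ge b(x)-b(x^*),\qquad b=\LL^3(\cdot,-W\ell).
\]
Off a set of negligible mass, we may replace $x^*$ by $z+2r$ at a cost of at most $A^3\sqrt r$, and $|F(z+2r)|\le A^3\sqrt r$. Write $\nabla$ for increments from $z+2r$. On an interval of length $\ell/A$ we then have
\begin{equation}\label{eq:touch}
\nabla h\ge\nabla b-A^3\sqrt r,\qquad\nabla h+\nabla\tilde g\le A^3\sqrt r.
\end{equation}
The same holds to the left of $z-2r$, with $b=\LL^3(\cdot,W\ell)$. If the infimum is the one defining $g_0$, exchange $h$ with $\tilde g$ and $\LL^3$ with $\LL^2$, and use $|g-\tilde g|\le A$.

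Given $\LL^3$, the left and right events are independent. By Cauchy--Schwarz and symmetry, their joint probability is at most the largest probability that two independent copies of $(h,\tilde g)$ satisfy \eqref{eq:touch} with a common $b$. If $b$ were Brownian, this would be survival in the cone \eqref{eq:cone}.

In the original units, $\LL^3$ has duration at least $\tau$ and the interval has length $1/A$. By (L1) and (L2), the increments of $b$ have a bounded density with respect to a Brownian motion with drift $O(W/\tau)$. Since $W^2/A\to0$, the Cameron--Martin density of this drift has bounded moments. By H\"older's inequality, the joint probability is at most $A^C(r/\ell)^{2+\gamma}$.

The events \eqref{eq:touch} involve only increments outside $(z-2r,z+2r)$. So by \eqref{eq:nu}, the term $\Psi_r-\Psi_{2r}$ contributes at most $A^CL^{c_*}r^{-5/2}(r/\ell)^{2+\gamma}$ to $Q_z$. The term $\Psi-\Psi_{r_0}$ is bounded in the same way, with the total mass of $|O_z|$ in place of \eqref{eq:nu}. The term $\Psi_{r_1}$ is bounded by \eqref{eq:nu} alone. Since $\gamma<1/2$,
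\[
|Q_z|\le A^CL^{c_*}\ell^{-2-\gamma}.
\]
There are at most $L$ values of $i$ and $W\ell$ values of $z$. So the left side of \eqref{eq:goal} is at most $A^CWL^{c_*-2\gamma/3}$. This is $O(L^{-c})$ when $\delta$ is small.
\end{proof}

\section{Proof of Proposition \ref{p:stab}}
\subsection{The four parameters}
We first show that for $\theta,\theta'$ near $0$,
\begin{equation}\label{eq:lip}
\|\LL^\theta-\LL^{\theta'}\|\le C|\theta-\theta'|.
\end{equation}
For $a$ and $b$ this is \eqref{eq:gauge}. For $\sigma$ it follows in the same way, since the kernel at a nearly optimal pair has $L^2$ norm at most $Cw^{1/8}$.

Suppose it fails for $\mu$. Then there are $\sigma,\mu,\mu'\to0$ for which the distance $\lambda$ between the two landscapes satisfies $|\mu-\mu'|=o(\lambda)$. By \eqref{eq:crit}, $\lambda\to0$. By scale invariance the sequence is tame, and Proposition~\ref{p:comp} gives a limit with $\|D_0\|=1$. For $(h,g)\in\KK_R$, put $H(\mu)=\E f(h\LL^{(0,0,\sigma,\mu)}_{0,1}g)$. Then
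\[
\int_0^s\Delta_0\big(f,h(e^{-t}\cdot),g(e^{-t}\cdot)\big)\,dt=\int_0^s\big(H(\mu'+t)-H(\mu+t)\big)\,dt=O(|\mu-\mu'|).
\]
Divide by $\lambda$ and pass to the limit. Then divide by $s$ and let $s\to0$. We find $D_0=0$ on every $\KK_R$. By splitting, $D_0=0$ everywhere, a contradiction.

By \eqref{eq:lip}, for fixed $\vartheta\in\R^4$ and any $\theta,\lambda\to0$, the sequence $(\LL^{\bar\theta+\lambda\vartheta},\LL^{\bar\theta},\lambda)$ is tame. We evaluate its limits on the data $g(y)=py$ and $h=0$ at the origin, $h=-\infty$ elsewhere. With $X=\sup_y\LL_{0,1}(0,y)$, (L1) gives
\[
h\LL^\theta_{0,1}g\overset{d}{=}a+\tfrac14e^{-\sigma-2\mu}(b+p)^2+e^\sigma X.
\]
So for $\vartheta=(a,b,\sigma,\mu)$ and smooth $f$, every limit satisfies
\begin{equation}\label{eq:test}
D_0(f,h,g)=\E\Big[\frac{df}{du}\big(X+\tfrac14p^2\big)\Big(a+\tfrac12bp-\tfrac14(\sigma+2\mu)p^2+\sigma X\Big)\Big].
\end{equation}
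Since $X$ is not constant, finitely many choices of $f$ and $p$ determine $\vartheta$. By Proposition~\ref{p:liou}, the space of all $D_0$ therefore has dimension exactly four, and $D_0$ is determined by these values. In particular, every $D_0$ satisfies \eqref{eq:test} for a unique $\vartheta$, with $|\vartheta|\le C\|D_0\|$, and it is the limit of the corresponding sequence of landscapes.

\subsection{The induction}
Put $|\theta|_n=K^{2n/3}|a|+K^{n/3}|b|+|\sigma|+|\mu|$ and $E_n(\theta)=\|(M^{[\theta]})^{(n)}-\LL^{\bar\theta}\|$. Index the given fields by $k$. By \eqref{eq:crit}, $E_n(0)\to0$ as $k\to\infty$ for each $n$. Let $n_k\to\infty$, and put $\lambda_n=n_k^{-1}K^{-c_*n}$. We seek parameters $\theta_n$ such that
\begin{equation}\label{eq:H}
(M^{[\theta_{n-1}]})^{(n)}\text{ satisfies }\T(300,C_0),\qquad E_n(\theta_n)\le\lambda_n,\qquad|\theta_n-\theta_{n-1}|_n\le C_1\lambda_n.
\end{equation}
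The constant $C_1$ is chosen below. If $n_k$ grows slowly enough, \eqref{eq:H} holds for $n\le n_k$ with all parameters equal to $0$.

Suppose that for infinitely many $k$ the construction reaches a level $n>n_k$ at which no choice of $\theta_n$ satisfies \eqref{eq:H}. Write $\lambda=\lambda_n$, $\theta=\theta_{n-1}$ and $\tilde M=(M^{[\theta]})^{(n)}$. For $m<n$ we have $|\theta-\theta_m|_m+|\theta-\theta_{m-1}|_m\le CC_1\lambda_m$, which tends to $0$. So for $1\le j\le n$ the field $\tilde M^{(-j)}$ satisfies $\T(200,2C_0)$. By \eqref{eq:gauge} and \eqref{eq:lip} it also satisfies \eqref{eq:tame}.

Lemma~\ref{l:point} now shows that $\tilde M$ satisfies $\T(300,C_0)$, which is the first part of \eqref{eq:H}. Since $E_{n-1}(\theta)\le\lambda_{n-1}$, \eqref{eq:step} gives $E_n(\theta)\le C\lambda$, with $C$ independent of $C_1$. Moreover $10\log_K(1/\lambda)\le n/2$, and the defects at levels $m\ge n/2$ are at most $K^{-n/8}\le\lambda^{20}$. Thus $(\tilde M,\LL^{\bar\theta},\lambda)$ is tame.

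Take a limit $D_0$ and the corresponding $\vartheta$. Its size is bounded independently of $C_1$, and we choose $C_1$ larger than this bound. Along a subsequence,
\begin{equation}\label{eq:gain}
\|\tilde M-\LL^{\bar\theta+\lambda\vartheta}\|=o(\lambda).
\end{equation}
Define $\theta_n$ by adding $\lambda\vartheta$ to $\theta$ in the units of level $n$. The third part of \eqref{eq:H} holds.

By \eqref{eq:gauge} and \eqref{eq:lip}, the sequence $((M^{[\theta_n]})^{(n)},\LL^{\bar\theta_n},\lambda)$ is also tame. With $\vartheta=(a,b,\sigma,\mu)$, its error at $(f,h,g)$ equals the error in \eqref{eq:gain} at
\[
\big(f(\cdot-\lambda a),\ h(x)+\lambda bx,\ g(y)-\lambda by\big).
\]
For $(h,g)\in\KK_R$ these data have bounded weight. So every limit of this sequence vanishes on $\KK_R$, and hence everywhere. Proposition~\ref{p:comp} gives $E_n(\theta_n)=o(\lambda)$. Thus \eqref{eq:H} holds at level $n$, a contradiction.

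For large $k$, therefore, \eqref{eq:H} holds for all $n$. The $\theta_n$ converge to a limit $\theta$ with $|\theta-\theta_n|_n\le C\lambda_n$. By \eqref{eq:gauge} and \eqref{eq:lip}, $E_n(\theta)\le C\lambda_n$, and $\T(200,2C_0)$ holds at every level. Since $n_k\to\infty$, this proves the proposition.\qed

\appendix
\section{Comparison with the stochastic heat equation}\label{app}
We prove Lemma~\ref{l:entry}. Let $\ZZ(s,x;t,y)$ be the fundamental solution of \eqref{eq:she}, and $\mathsf p$ its mean. The law of $\ZZ/\mathsf p$ does not depend on $x,y$. By \cite{CGh1,CGh2}, uniformly in $t\ge1$,
\begin{equation}\label{eq:kpztail}
\P\big(|\log\ZZ(0,0;t,0)+t/24|>ut^{1/3}\big)\le Ce^{-cu^{3/2}}.
\end{equation}
By \cite{Wu}, as $T\to\infty$, locally uniformly in $(x,y)$,
\begin{equation}\label{eq:wu}
(T/2)^{-1/3}\big\{\log\ZZ(0,2^{1/3}T^{2/3}x;T,2^{1/3}T^{2/3}y)+T/24\big\}\Rightarrow\LL_{0,1}(x,y).
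\end{equation}

We use SHE units. Time is divided by $r_*$, and $S_n-vn$ is divided by $\sqrt{(1-v^2)r_*}$. The spatial mesh is then of order $\eps$. Let $\ZZ^\eps$ be $Z$ divided by the mesh, extended to be constant on cells. These kernels compose by ordinary integration. Write $\mathsf l=\log(1/\eps)$.

\smallskip\noindent\emph{Step 1: chaos bounds.} Consider $n$ steps between fixed endpoints, and let $p=\E Z$. Expanding the product as in \cite[Lemma 2.1]{CG},
\begin{equation}\label{eq:chaos}
Z/p=1+\sum_{k\ge1}\eps^{k/2}\sum_{z_1,\dots,z_k}\mathsf b(z_1,\dots,z_k)\prod_{l=1}^ks_l\,\omega_{z_l}.
\end{equation}
Here $\mathsf b$ is the probability that the random walk bridge visits the time-ordered points $z_l$. The number $s_l\in[-1,1]$ is the slope from $z_l$ to $z_{l+1}$, where $z_{k+1}$ is the endpoint. It appears because the first step of a bridge has mean equal to the slope.

Suppose the slope of the whole bridge is bounded away from $\pm1$, or that $n$ is bounded. Then $\mathsf b\le C^k\sqrt n\prod_{l=0}^k(1+n_l)^{-1/2}$, where the $n_l$ are the time gaps. So the $k$th term has variance at most
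\begin{equation}\label{eq:var}
(C\eps\sqrt n)^k/\Gamma(\tfrac{k+1}2).
\end{equation}
If the duration is at most $1/U$ with $U$ large, hypercontractivity for bounded variables gives $\|Z/p-1\|_{L^m}\le1/4$ for $m=c\sqrt U$. Hence $\P(Z<p/2)\le Ce^{-c\sqrt U}$.

Now pin a path of duration $t$ and bounded speed to its chord at time intervals of order $1/U$. Each piece has $p\ge\eps^C$. So for $U\ge1$,
\begin{equation}\label{eq:crude}
\P\big(\log Z<-C(1+t)U\mathsf l\big)\le C(1+t)Ue^{-c\sqrt U}.
\end{equation}
For $U\ge r_*$ this holds deterministically, since each step has weight at least $c$.

\smallskip\noindent\emph{Step 2: one layer.} Let $\delta>0$ be small. On a layer of duration between $1$ and $2$, we couple $\omega$ with the white noise so that
\begin{equation}\label{eq:layer}
\|\ZZ^\eps(x,y)-\ZZ(x,y)\|_{L^2}\le\eps^c\,\mathsf p(x,y)\qquad\text{for all }|x-y|\le\eps^{-\delta}.
\end{equation}
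In both normalized chaos series, discard the terms with $k>\mathsf l/\sqrt{\log\mathsf l}$. By \eqref{eq:var} and its continuum analogue, they are smaller than any power of $\eps$. For the remaining terms $C^k=\eps^{-o(1)}$. Discard also the configurations with a time gap below $\eps^\delta$, or with a point farther than $\eps^{-\delta}$ from the chord. The computation giving \eqref{eq:var}, with Gaussian tail bounds for bridges, shows that this costs $\eps^{\delta/4-o(1)}$ in $L^2$.

On the remaining configurations, each $s_l$ equals $v+O(\eps^{1-2\delta})$. By Stirling's formula, each lattice transition probability equals its Gaussian approximation with relative error $O(\eps^{1-C\delta})$. Partition the layer into blocks of lattice cells with sides of order $\eps^{1/4}$. Over a block, the Gaussian factors vary by a relative amount $O(\eps^{1/4-C\delta})$.

Both series are therefore within $\eps^c$ of one and the same multilinear polynomial. In one case it is evaluated at the normalized block sums of $\omega$, and in the other at the normalized block integrals of $\dot W$. The coefficients agree because $2\eps v^2\sqrt{r_*/(1-v^2)}=1$. By the Berry--Esseen theorem, the quantile coupling in each block has $L^2$ error at most $\eps^{1/2}$. Coupling the blocks independently changes the part of degree $k$ by at most $k\eps^{1/2}$ times its norm. This proves \eqref{eq:layer}.

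\smallskip\noindent\emph{Step 3: many layers.} Let $1\le t\le\mathsf l^5$. Cut $[0,t]$ into such layers and couple them independently. Let $\pi,\pi'$ be probability measures on $[-\mathsf l^{100},\mathsf l^{100}]$. We claim that
\begin{equation}\label{eq:many}
\P\Big(\Big|\log\iint\ZZ^\eps(0,x;t,y)\,\pi(dx)\pi'(dy)-\log\iint\ZZ(0,x;t,y)\,\pi(dx)\pi'(dy)\Big|>1\Big)\le\eps^c.
\end{equation}
First restrict each layer to $|x-y|\le\eps^{-\delta}$, and exchange the layers one at a time. Condition on all layers but one. Let $X$ and $X^\eps$ be the two versions of the integral, and $\bar X$ the conditional mean of $X$. By \eqref{eq:layer}, $\|X^\eps-X\|_{L^2}\le\eps^c\bar X$. By Jensen's inequality and \eqref{eq:kpztail}, $\E[\bar X/X]\le C$. So, with a smaller $c$, we have $|X^\eps/X-1|\le\eps^c$ and $X\ge\eps^c\bar X$ off an event of probability $\eps^c$.

Summing over the layers proves \eqref{eq:many} for the restricted kernels. Replacing the layers by their means, one at a time, shows that the restricted integrals exceed $e^{-\mathsf l^C}$ off an event of probability $\eps^c$. The parts removed by the restriction have mean at most $e^{-\eps^{-\delta}}$. This proves \eqref{eq:many}.

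\begin{proof}[Proof of Lemma \ref{l:entry}]
Define $M^I$ by summing over the paths that stay strictly between the lattice paths that follow $\partial I$. Any other path meets one of these two. The logarithm of a sum of $k$ terms exceeds the largest logarithm by at most $\log k$. So $M^{(n)}$ satisfies (F1)--(F3) with defect $C(\mathsf l+n)(TK^n)^{-1/3}$. Since $T\sim\mathsf l^4$, this gives (a). For fixed $n$, passing to $M^{(n)}$ only multiplies $T$ by $K^n$, so we take $n=0$.

For (c), let $\pi$ and $\pi'$ give each lattice cell a mass proportional to the supremum over that cell of $e^{(T/2)^{1/3}h}$ and $e^{(T/2)^{1/3}g}$, respectively. By (b), proved next, and \eqref{eq:xi}, we may first restrict $g$ to a large compact set. Sums and maxima differ by $O(\mathsf l)=o(T^{1/3})$ on the logarithmic scale. So (c) follows from \eqref{eq:many} and \eqref{eq:wu}.

For (b), note that $\eps^c\le e^{-u^\kappa}$ when $u\le\mathsf l^{90}$. If $u+|x-y|\le\mathsf l^{90}$, then \eqref{eq:Tup} follows from \eqref{eq:many} and \eqref{eq:kpztail}. Otherwise it follows from Markov's inequality, because $\E Z\le Ce^{-cT^{1/3}(x-y)^2}$ by Hoeffding's inequality.

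For \eqref{eq:Tlow} there are three cases. If the duration in SHE units is at most $1$, use \eqref{eq:crude} with $U=u$. If $u\ge\mathsf l^{90}$, use \eqref{eq:crude} with $U=\sqrt u$. In the remaining case use \eqref{eq:many} and \eqref{eq:kpztail}.
\end{proof}

\end{document}
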